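# Absence of crystalline order in the two-dimensional electron gas at positive temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Mermin–Wagner theorem for charges in the plane that repel through $|x|^{-s}$, $0<s<2$, in a neutralizing background. The case $s=1$ is the two-dimensional electron gas. At every positive temperature there are no Bragg peaks, either classically or for quantum particles in a constant magnetic field. For the classical grand-canonical gas we also prove that bulk limits are translation invariant and that Bragg amplitudes decay as a power of the volume. No hypothesis on correlations or screening is made.

## 1. Introduction

### 1.1 The problem and previous results

Mermin [Me] showed that planar systems with short-range forces have no crystalline order at positive temperature. Fröhlich and Pfister [FP] and Richthammer [Ri] proved that their classical Gibbs states are translation invariant. For the potential $|x|^{-s}$ these theorems require $s>2$. They therefore miss the two-dimensional Wigner crystal, where $s=1$.

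Baus [Ba] found that Mermin's inequality reaches $s=2$ but not $s=1$. Chakravarty and Dasgupta [CD] and Alastuey and Jancovici [AJ] argued that the conclusion nevertheless holds for classical electrons. Muto and Aoki [MA] note that these arguments are not rigorous, and they observe power-law decay of positional order numerically. See [Lew] for a survey.

The best rigorous long-range result is due to Leblé [Le], who proved translation invariance of bulk limits of the classical logarithmic gas ("$s=0$"). His proof uses fine estimates specific to that gas. For $0<s<2$, Peilen and Serfaty [PS] proved local laws and the existence of classical limit points. At zero temperature, Muratov and Simon [MS] have announced that the classical $s=1$ gas does crystallize. To our knowledge, absence of crystalline order at positive temperature was open for every $0<s<2$, in both the classical and the quantum case.

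### 1.2 Results

Fix $0<s<2$, $\beta>0$ and $g(x)=|x|^{-s}$. Let $\Omega\subset\mathbb R^2$ be bounded and open. We identify a finite set $X\subset\Omega$ with its counting measure, write $\mu(f)=\int f\,d\mu$, and put
$$q=X-1_\Omega\,dx,\qquad \mathsf U(\mu)=\frac12\iint_{x\ne y}g(x-y)\,d\mu(x)\,d\mu(y),$$
$$U(X)=\mathsf U(q),\qquad H(X)=U(X)+X(V).$$
Here $V$ is a Borel function with $|V|\le M$. It may contain a chemical potential or a field that pins a crystal. We consider three laws for $X$.

* **(C)** The canonical law, with density proportional to $e^{-\beta H}$ on $\Omega^N$.
* **(Q)** The law of the positions in the state $\Gamma=e^{-\beta\mathsf H}/\operatorname{Tr}e^{-\beta\mathsf H}$. Here $\mathsf H=T+H$ and $T=\hbar^2\sum_{j=1}^N(-i\nabla_j-\mathbf A(x_j))^2$, with Dirichlet conditions and $\mathbf A$ linear. The particles are fermions or bosons with finitely many spin states.
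* **(G)** The grand-canonical law $Z^{-1}e^{-\beta H(X)}dX$, where $dX=\sum_n dx_1\cdots dx_n/n!$.

Fix a compact set $K\subset\mathbb R^2\setminus\{0\}$. The *Bragg amplitude* of a region $Q$ is
$$\mathcal B(Q)=\sup_{k\in K}\Big|\sum_{x\in X\cap Q}e^{ik\cdot x}\Big|.$$
The supremum is taken sample by sample, so $\mathcal B$ detects a crystal even if its position and orientation are random. Let $\tau_a(B)$ be the total variation distance between the laws of $X\cap B$ and $(X+a)\cap B$. We write $B(z,r)$ for closed discs and $B_r=B(0,r)$. Fix a bounded open convex set $\Omega_0$ of area one.

**Theorem 1.** *Consider (C) or (Q) with $\Omega=L\Omega_0$ and $N=L^2$. Let $2\le\ell\le L$, and suppose that $|V|\le1/\ell$ at distance more than $L/\ell$ from $\partial\Omega$. Let $Q$ range over a grid of squares of side $\ell$. Then, for $|a|\le1$,*
$$\sum_Q\mathbb E\,\mathcal B(Q)+\int_\Omega\tau_a\big(B(z,\ell^{1/8}/2)\big)\,dz\le\frac{CN}{\sqrt{\log\ell}},$$
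*where $C$ does not depend on $L,\ell,V,a$. In particular, $\mathbb E\,\mathcal B(\Omega)\le CN/\sqrt{\log N}$ if $V=0$.*

Thus polycrystals are excluded too. Taking $\ell=1/h$ shows that a pinning field of strength $h$ induces a Bragg amplitude of at most $C|\log h|^{-1/2}$ per particle as $N\to\infty$.

**Theorem 2.** *Consider (G).*

*(a) Fix $A>1$. Suppose that $B_\lambda\subset\Omega\subset B_{\lambda^A}$ with $\lambda\ge2$, and that $V$ is constant on $B_\lambda$. Then*
$$\tau_a(B_{\sqrt\lambda/2})\le C/\sqrt{\log\lambda}\qquad(|a|\le1).$$
*Any sequence of such laws with $\lambda\to\infty$ is tight, and all its limit points are translation invariant.*

*(b) Let $\Omega=L\Omega_0$ with $L\ge 2$, and let $V$ be constant at distance more than $\sqrt L$ from $\partial\Omega$. With $\kappa=\min_K|k|$,*
$$\mathbb E\,\mathcal B(\Omega)\le CL^{2-\nu},\qquad \nu=c_0\min\Big\{1,\frac{\kappa^2}{1+\beta}\Big\},$$
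*where $c_0>0$ depends only on $s$ and $M$.*

Part (b) is an analogue of the McBryan–Spencer bound for spins [McS]. Its exponent has the form $|k|^2/\beta$ that elasticity theory predicts at low temperature [NH]. We do not prove the power law for (C) or (Q), and we make no claim about orientational order.

### 1.3 Method

The starting point is the entropy argument by which Assiotis and Suzuki [AS] prove tail triviality of $\mathsf{Sine}_\beta$, which has its roots in [FP]. One translates a region of size $R$ by $\pm a$ and adds the two relative entropies. The first-order terms cancel, and the remainder is bounded uniformly in $R$ by scale invariance.

In [AS] a bounded pair correlation suffices to estimate the remainder. Here that estimate would diverge like $R^{2-s}$. We use area-preserving deformations, as in [Le] and in the spirit of the transverse modes of [CD, AJ]. They fix the background, so the cost depends only on the neutral measure $q$. Proposition 4 bounds this cost by the energy, on many scales at once. It is related to the commutator estimates of [RS], but we prove it directly. Averaging over the centre of the deformation then gives Theorem 1 from a bound on the total energy alone, which is why quantum systems can be treated.

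**Constants.** In Sections 2 and 3, constants depend only on $s$. Later, $C$ may depend on all fixed parameters, but numbered constants $c_i,C_i$ depend only on $s$ and $M$.

## 2. The energy, scale by scale

We use a smooth Fefferman–de la Llave decomposition [FL]. Choose a smooth radial $\eta\ge0$ supported in $B_1$, normalized so that
$$g(x)=\int_0^\infty(\eta*\eta)(x/r)\,r^{-1-s}dr.$$
Write $g=g_0+g_1$, where $g_0$ is the part $r<1$. Then $g_1$ is bounded, $g_0\ge0$ is supported in $B_2$, and $|\nabla^mg_0(x)|\le C|x|^{-s-m}$ for $m\le2$. With $\eta_{z,r}=\eta((\cdot-z)/r)$,
$$E(\mu):=\frac12\iint g_1(x-y)\,d\mu\,d\mu=\frac12\int_1^\infty\!\!\int\mu(\eta_{z,r})^2\,\frac{dz\,dr}{r^{3+s}},\tag{1}$$
$$U(X)=\frac12\sum_{x\ne y}g_0(x-y)+E(q)-\sum_x\Big(\frac{g_1(0)}2+g_0*1_\Omega(x)\Big)+\frac12\int_\Omega g_0*1_\Omega.\tag{2}$$
Sums over $x,y$ run over $X$.

Partition the plane into equal squares so small that $g_0(x-y)\ge1$ within each square. By Cauchy–Schwarz, for any function $0\le\chi\le1$,
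$$\sum_{|x-y|\le3}\chi(x)\chi(y)\le C\sum_x\chi(x)+C\sum_{x\ne y}\chi(x)\chi(y)g_0(x-y).\tag{3}$$

Put $\|f\|_r=\max_{m\le2}r^m\|\nabla^mf\|_\infty$ and
$$D_r[\mu](z)=\sup\{|\mu(f)|:\ f\in C^2,\ \operatorname{supp}f\subset B(z,3r),\ \|f\|_r\le1\}.$$
We abbreviate $D_r=D_r[q]$. Note that $D_r\le4D_{r'}$ for $r\le r'\le2r$.

**Lemma 3.** *For every finite signed measure $\mu$ of compact support,*
$$\int_1^\infty\!\!\int D_r[\mu](z)^2\,\frac{dz\,dr}{r^{3+s}}\le CE(\mu)+C\int|\mu|(B(y,1))^2dy.$$

*Proof.* Fix $\psi\in C_c^\infty$ equal to $1$ on $B_3$. Let $\psi_\xi(x)=\psi(x)e^{i\xi\cdot x}$ and $\langle\xi\rangle^2=1+|\xi|^2$. An admissible $f$ has the form $F((\cdot-z)/r)$, with $F=\psi F$ and $\|F\|_{H^2}\le C$. Fourier inversion and Cauchy–Schwarz give
$$D_r[\mu](z)^2\le C\int\langle\xi\rangle^{-4}\big|\mu\big(\psi_\xi((\cdot-z)/r)\big)\big|^2d\xi .$$
By Plancherel's theorem in $z$ and the rapid decay of $\hat\psi$,
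$$\int D_r[\mu]^2dz\le Cr^4\int\langle rk\rangle^{-4}|\hat\mu(k)|^2dk.$$
The left side of the lemma is therefore at most $C\int w|\hat\mu|^2$, where $w(k)=\int_1^\infty r^{1-s}\langle rk\rangle^{-4}dr$.

The Fourier multiplier of $E$ is a constant times $\int_1^\infty r^{1-s}|\hat\eta(rk)|^2dr$, and $\hat\eta$ is bounded below on $B_1$. For $|k|\le1/2$ we have $w(k)\le C\int_1^{1/|k|}r^{1-s}dr$, so these frequencies contribute at most $CE(\mu)$. For $|k|>1/2$ we have $w(k)\le C\langle k\rangle^{-4}$. The inverse Fourier transform of $\langle k\rangle^{-4}$ is bounded and decays exponentially, which gives the second term. ∎

Define the *local energy*
$$\mathcal E(R)=X(B_R)+\sum_{x\ne y\in X\cap B_R}g_0(x-y)+\int_1^R\!\!\int_{B_R}D_r(z)^2\,\frac{dz\,dr}{r^{3+s}}.$$
By (2), (3) and Lemma 3,
$$\mathcal E(\infty)+\int X(B(y,1))^2dy\le C\big(U(X)+CX(\Omega)+C|\Omega|\big).\tag{4}$$

## 3. The cost of a local translation

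Let $\lambda$ be large. Set
$$R_j=8^{j-1}\sqrt\lambda\quad(1\le j\le J),\qquad b=R_1/2,$$
where $J$ is maximal with $6R_J\le\lambda$. Thus $J=\log\lambda/\log64+O(1)$.

Fix a unit vector $e$ and a smooth divergence-free field supported in $B_3$ and equal to $e$ on $B_2$. The rotated gradient of a cut-off linear function will do. Let $\varphi_t$ be its flow. For $\mathbf t\in[-1,1]^J$, define
$$x+u_j(x)=R_j\,\varphi_{t_j/R_j}(x/R_j).$$
Then $u_j=t_je$ on $B_{R_j}$ and $u_j=0$ outside $B_{3R_j}$. For $m\le2$ and $n=1,2$,
$$|\nabla^mu_j|\le CR_j^{-m},\qquad|\nabla^m\partial_{t_j}^nu_j|\le CR_j^{1-m-n}.\tag{5}$$

Let $\Phi_{\mathbf t}$ be the composition of these maps, with $j=1$ applied first. The maps of index greater than $j$ translate $B_{3R_j}$ rigidly, so
$$\Phi_{\mathbf t}(x)=x+\sum_ju_j(x).$$
This diffeomorphism preserves area and satisfies $|\nabla\Phi_{\mathbf t}-I|\le1/4$. It is the identity outside $B_{\lambda/2}$, and on $B_{R_1}$ it is the translation by $e\sum_jt_j$. We call $\{R_j\le|x|\le3R_j\}$ the $j$-th annulus.

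The long ranges will be controlled by
$$\mathcal T=\int_{R_1}^\infty\!\!\int\omega_r(z)D_r(z)^2\,\frac{dz\,dr}{r^{3+s}}+\sum_j\frac{D_{R_j}(0)^2}{R_j^{2+s}},\qquad \omega_r(z)=\frac{1_{|z|\le5\max(r,R_J)}}{\max(r,|z|)^2}.$$
Note that $\int\omega_r\le CJ$ for $r\ge R_1$.

**Proposition 4.** *Suppose that $B_\lambda\subset\Omega$. For every $X$ there are functions $h_j$, with $h_j(0)=0$, such that*
$$\Big|U(\Phi_{\mathbf t}X)-U(X)-\sum_jh_j(t_j)\Big|\le C\,\mathcal T\max_jt_j^2,$$
$$|h_j(t)+h_j(-t)|\le Ct^2R_j^{-2}\,\mathcal E(5R_j).$$

*Proof.* Write $\Phi=\Phi_{\mathbf t}$ and $\partial_j=\partial_{t_j}$. The last two terms of (2) do not change, because $g_0*1_\Omega$ is constant on $B_{\lambda/2}$.

*Step 1: the short-range part.* Only pairs with $|x-y|\le3$ contribute. The segment $[x,y]$ meets at most one annulus, say the $j$-th. Then $\Phi x-\Phi y$ depends only on $t_j$, and $|\partial_j^n(\Phi x-\Phi y)|\le CR_j^{-n}|x-y|$. Hence
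$$|\partial_j^2g_0(\Phi x-\Phi y)|\le CR_j^{-2}|x-y|^{-s}\le CR_j^{-2}(1+g_0(x-y)).$$
By (3), the first term of (2) is a sum of functions of the single variables $t_j$, with second derivatives bounded by $CR_j^{-2}\mathcal E(5R_j)$.

*Step 2: a fixed range $r\ge1$.* Since $\Phi$ preserves $1_\Omega dx$, the charge of $\Phi X$ is $\Phi_*q$. Call $j$ *inner* if $R_j<r$, and *outer* otherwise. In (1), make the area-preserving substitution $z\mapsto z+\sum_{j\text{ outer}}u_j(z)$. The integral over $z$ becomes $\int q(f)^2dz$, where
$$f=\eta\circ F,\qquad F(x)=\frac{x-z}r+\sum_ja_j(x),\qquad a_j(x)=\begin{cases}(u_j(x)-u_j(z))/r,&j\text{ outer},\\ u_j(x)/r,&j\text{ inner}.\end{cases}$$
Let $F_i$ be $F$ with the inner terms $j<i$ omitted. The outer terms total at most $|x-z|/(4r)$ in size, and the inner terms at most $C\sum_j1/R_j\le1/4$. So every $\eta\circ F_i$ is supported in the interior of $B(z,2r)$. All norms below are taken on this disc.

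Put $\varrho=\max(r,|z|)$. By (5), the following hold for $n=1,2$.

* If $j$ is outer, then $\|a_j\|_r\le C/R_j$ and $\|\partial_j^na_j\|_r\le CR_j^{-n}$. Also $a_j=0$ unless $B(z,2r)$ meets the $j$-th annulus, which forces $\varrho\le5R_j$.
* If $j$ is inner, then $a_j$ is supported in $B_{3R_j}$, with $\|a_j\|_{R_j}\le C/r$ and $\|\partial_j^na_j\|_{R_j}\le CR_j^{1-n}/r$. Also $a_j=0$ unless $|z|\le5r$.

Let $\xi$ be $\eta$ or one of its derivatives of order at most two, and put $d_i=1_{|z|\le5r}D_{R_i}(0)$. For inner $i$, the difference $\xi\circ F_i-\xi\circ F_{i+1}$ is supported in $B_{3R_i}$ and has $\|\cdot\|_{R_i}$-norm at most $C$. Telescoping over all inner $i$ gives
$$|q(v\,\xi\circ F)|\le C\|v\|_r\Big(D_r(z)+\sum_{i\text{ inner}}d_i\Big).\tag{6}$$
If $j$ is inner and $v$ is supported in $B_{3R_j}$, telescoping over $i<j$ gives
$$|q(v\,\xi\circ F)|\le C\|v\|_{R_j}\sum_{i\le j}d_i.\tag{7}$$

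The derivatives of $f$ are
$$\partial_jf=\nabla\eta(F)\cdot\partial_ja_j,\qquad \partial_j\partial_kf=\nabla^2\eta(F)(\partial_ja_j,\partial_ka_k)+\delta_{jk}\nabla\eta(F)\cdot\partial_j^2a_j.$$
Use (6) when all indices are outer, and (7) when the smaller index $j$ is inner. In the latter case $\|\partial_ka_k\|_{R_j}\le C/R_k$ for every $k\ge j$, so
$$\|\partial_j^2a_j\|_{R_j}+\sum_{k\ge j}\|\partial_ja_j\otimes\partial_ka_k\|_{R_j}\le\frac C{rR_j}.$$
Set $\hat D=D_r(z)+r\sum_{i\text{ inner}}d_i/R_i$. Summing geometric series, we find
$$|q(f)|\le C\hat D,\qquad\sum_j|q(\partial_jf)|\le\frac{C\hat D}{\varrho},\qquad\sum_{j,k}|q(\partial_j\partial_kf)|\le\frac{C\hat D}{\varrho^2}.$$
All derivatives vanish for $|z|>5\max(r,R_J)$. Therefore
$$\sum_{j,k}\big|\partial_j\partial_k\,[q(f)^2]\big|\le C\omega_r(z)\hat D^2.\tag{8}$$

*Step 3: the ranges $r\le R_1$.* All indices are outer, and $B(z,2r)$ meets at most one annulus. So $q(f)^2$ depends on at most one variable $t_j$. By (6), its second derivative is bounded by $CR_j^{-2}D_r(z)^21_{|z|\le5R_j}$. These ranges thus give a sum of the same form as in Step 1.

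*Step 4: the ranges $r>R_1$.* Put $y_i=D_{R_i}(0)/R_i$. Since the $R_i$ grow geometrically and $s>0$,
$$\int_{R_1}^\infty\Big(\sum_{R_i<r}y_i\Big)^2\frac{dr}{r^{1+s}}=\frac1s\sum_{i,j}\frac{y_iy_j}{\max(R_i,R_j)^s}\le C\sum_i\frac{y_i^2}{R_i^s}.$$
Hence the integral of (8) against $r^{-3-s}dz\,dr$ over $r>R_1$ is at most $C\mathcal T$. By Taylor's formula, these ranges contribute an affine function of $\mathbf t$, up to an error $C\mathcal T\max_j t_j^2$. We absorb its linear part into the $h_j$. It cancels in $h_j(t)+h_j(-t)$. ∎

## 4. From local order to Bragg amplitudes

Let $\zeta=\eta/\int\eta$ and $\zeta_b=b^{-2}\zeta(\cdot/b)$. Define
$$O_{z,k}(X)=\sum_x\zeta_b(x-z)e^{ik\cdot x},\qquad n(z)=b^{-2}X(B(z,2b)),$$
so that $|O_{z,k}|\le Cn(z)$. Let
$$m(z)=\sup|\mathbb E[w\,O_{z,k}]|,$$
where $w\in\mathbb C$ and $k\in K$ range over measurable functions of $X\setminus B(z,\lambda)$ with $|w|\le1$.

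**Lemma 5.** *Let $\Omega=L\Omega_0$ and $\lambda^2\le\ell\le L$. If $\mathbb E\int X(B(y,1))^2dy\le CL^2$, then for a grid of side $\ell$,*
$$\sum_Q\mathbb E\,\mathcal B(Q)\le\sqrt2\int m(z)\,dz+CL^2\ell^{-1/4}.$$
*A set of area $\varepsilon L^2$ contributes at most $C\sqrt\varepsilon L^2$ to the integral.*

*Proof.* By Young's inequality, $\mathbb E\int X(B(z,r))^2dz\le Cr^4L^2$ for $r\ge1$. In particular $\mathbb E\int n^2\le CL^2$, and the last assertion follows by Cauchy–Schwarz.

Replace the sum in $\mathcal B(Q)$ by $F_Q(k)=\int_QO_{z,k}\,dz$. Only particles within distance $b$ of the grid lines are affected. By Cauchy–Schwarz, their expected number is at most $CL^2(b/\ell)^{1/2}$.

The function $|F_Q|$ has Lipschitz constant at most $C\ell\int_Qn$. So we may replace $K$ by an $\ell^{-2}$-net $K'\subset K$ with at most $C\ell^4$ points, at total expected cost $CL^2/\ell$.

For $\iota=(w,k)\in\{\pm1,\pm i\}\times K'$, put $G_\iota=\operatorname{Re}(wF_Q(k))$. Then $\max_{K'}|F_Q|\le\sqrt2\max_\iota G_\iota$. Let $P_\iota$ be probability weights proportional to $\exp(\ell^{-3/2}G_\iota)$. Their entropy is at most $C\log\ell$, so
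$$\max_\iota G_\iota\le\sum_\iota P_\iota G_\iota+C\ell^{3/2}\log\ell.$$
Only $CL^2/\ell^2$ squares contribute, so the last term totals at most $CL^2\ell^{-1/2}\log\ell$.

Let $P^z$ be the weights computed after deleting the particles in $B(z,\lambda)$. Then $\sum_\iota|P_\iota-P^z_\iota|\le2\ell^{-3/2}X(B(z,\lambda))$, and hence
$$\sum_\iota P_\iota G_\iota\le\int_Q\Big(\sum_\iota P_\iota^z\operatorname{Re}(wO_{z,k})+C\ell^{-3/2}X(B(z,\lambda))\,n(z)\Big)dz.$$
Conditioning on $X\setminus B(z,\lambda)$ shows that the first term of the integrand has expectation at most $m(z)$. The second contributes at most $C\ell^{-3/2}\lambda^2L^2\le CL^2\ell^{-1/2}$ in total. ∎

## 5. Proof of Theorem 1

We may assume that $\ell$ is large. In case (C), set $T=0$ and $\mathsf H=H$. Brackets denote thermal expectations.

**Step 1: the total energy.** Take the centres of the unit lattice squares contained in $\Omega$. Add $O(L)$ lattice vertices interior to their union, to obtain exactly $N$ points. The discs of radius $1/4$ about these points are disjoint and lie in $\Omega$.

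Every configuration with one particle in each disc has $H\le CN$. Indeed, the short-range terms in (2) are $O(N)$. Write $q=q'+q''$, where $q'$ is the sum of the neutral charges $\delta_x-1_\square$ of the lattice squares. Then $|q''|(\mathbb R^2)\le CL$, so $E(q'')\le CN$. Each square meeting $B(z,r)$ contributes $O(1/r)$ to $q'(\eta_{z,r})$. Thus $|q'(\eta_{z,r})|\le Cr$ and $\int|q'(\eta_{z,r})|dz\le CNr$, and (1) gives $E(q')\le CN$.

Let $Z(\beta)$ be $\frac1{N!}\int e^{-\beta H}$ or $\operatorname{Tr}e^{-\beta\mathsf H}$. The configurations above give $Z(\beta)\ge e^{-CN}$. In case (Q), use an (anti)symmetrized product of magnetic translates of one bump function, supported in the discs.

By (4), $H\ge-CN$, and this gives $Z(\beta/2)\le e^{CN}$. In case (Q) we also use
$$\operatorname{Tr}e^{-\beta T/2}\le2^N\prod_i\big(1-\tfrac12e^{-\beta\epsilon_i/2}\big)^{-1}\le2^N\exp\sum_ie^{-\beta\epsilon_i/2}\le e^{CN}.$$
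Here the $\epsilon_i$ are the one-particle kinetic eigenvalues. The last step is the diamagnetic inequality: the magnetic Dirichlet heat kernel is bounded in modulus by the free one.

Jensen's inequality now gives $\langle\mathsf H\rangle\le\frac2\beta\log\frac{Z(\beta/2)}{Z(\beta)}\le CN$. By (4),
$$\langle T\rangle+\mathbb E\,\mathcal E(\infty)+\mathbb E\int X(B(y,1))^2dy\le CN.\tag{9}$$

**Step 2: the two-sided entropy bound.** Let $\lambda=\ell^{1/4}$ and $G=\{z:\operatorname{dist}(z,\Omega^c)>\lambda+L/\ell\}$. Write $a=|a|e$. For $z\in G$, let $\Phi_\pm$ be the deformations centred at $z$ with all $t_j=\pm|a|/J$. They translate $B(z,2b)$ by $\pm a$. Let $I_\pm(z,a)$ be the relative entropy of the law of $\Phi_\pm X$ with respect to that of $X$.

In the classical case, area preservation gives
$$I_++I_-=\beta\,\mathbb E\big[H(\Phi_+X)+H(\Phi_-X)-2H(X)\big].\tag{10}$$

In case (Q), let $\Phi=\Phi_\pm$. The field $(\nabla\Phi)^{\mathsf T}\mathbf A\circ\Phi-\mathbf A$ is curl-free, because $\Phi$ preserves area and the magnetic field is constant. Write it as $\nabla\gamma$. Define a one-particle unitary by $(S\psi)(\Phi x)=e^{i\gamma(x)}\psi(x)$. It preserves $H_0^1(\Omega)$ and satisfies
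$$\big[(-i\nabla-\mathbf A)S\psi\big]\circ\Phi=e^{i\gamma}(\nabla\Phi)^{-\mathsf T}(-i\nabla-\mathbf A)\psi.\tag{11}$$

Let $\Gamma_\pm$ be $\Gamma$ conjugated by $S^{\otimes N}$. Its position law is the law of $\Phi_\pm X$, and it has the same von Neumann entropy as $\Gamma$. Its relative entropy with respect to $\Gamma$ is therefore $\beta\operatorname{Tr}\mathsf H(\Gamma_\pm-\Gamma)$. Relative entropy does not increase under a measurement [Lin]. Hence (10) holds with "$\le$" once we add $\beta\operatorname{Tr}T(\Gamma_++\Gamma_--2\Gamma)$ to the right side.

By (11), the deformed kinetic energy has coefficient matrix $\mathsf M_\pm=((\nabla\Phi_\pm)^{\mathsf T}\nabla\Phi_\pm)^{-1}$. It is the identity off the annuli. On the $j$-th annulus, (5) gives $|\mathsf M_++\mathsf M_--2I|\le CJ^{-2}R_j^{-2}$.

Now apply Proposition 4 and integrate over the centre $z\in G$. By Fubini's theorem:

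* each $R_j^{-2}\mathcal E(5R_j)$ integrates to at most $C\mathcal E(\infty)$;
* $\mathcal T$ integrates to at most $CJ\mathcal E(\infty)$, since $\int\omega_r\le CJ$ and $D_{R_j}\le4D_r$ for $R_j\le r\le2R_j$;
* the kinetic term contributes at most $CJ^{-1}\langle T\rangle$;
* $V$ contributes at most $C\lambda^2N/\ell$.

Since $I_-\ge0$ and $t_j^2\le J^{-2}$, (9) yields
$$\int_GI_+(z,a)\,dz\le\frac{CN}{\log\ell}.\tag{12}$$

**Step 3: conclusion.** The points outside $G$ and within distance $b$ of $\Omega$ form a set of area at most $CN\ell^{-3/4}$. On $B(z,b)$, the configurations $\Phi_+X$ and $X+a$ agree. Pinsker's inequality and (12) therefore give the bound on $\tau_a$.

For the Bragg amplitudes, use the Hellinger bound
$$|P'(F)-P(F)|^2\le2\big(P(|F|^2)+P'(|F|^2)\big)\operatorname{Ent}(P'|P).$$
Apply it to $F=wO_{z,k}$, with $(w,k)$ as in the definition of $m(z)$. The deformation does not change $(w,k)$, and
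$$O_{z,k}(\Phi_+X)=e^{ik\cdot a}O_{z,k}(X)+O(n(z)/b).$$
Consequently
$$\big|\mathbb E[(e^{ik\cdot a}-1)\,wO_{z,k}]\big|\le C\big(\mathbb E\,n(z)^2\big)^{1/2}\big(I_+(z,a)^{1/2}+b^{-1}\big).$$

Take for $a$ the two coordinate vectors of length $\min(1,1/\max_K|k|)$. For each $k\in K$, one of them satisfies $|e^{ik\cdot a}-1|\ge1/C$. Split $w$ according to which one does, and divide by $e^{ik\cdot a}-1$. Then Cauchy–Schwarz and (12) give $\int_Gm\le CN/\sqrt{\log\ell}$. Lemma 5 completes the proof. ∎

## 6. Local energy bounds for the grand-canonical gas

Theorem 2 needs energy bounds around a prescribed point. Throughout this section the law is (G), $\lambda$ is large, and $B_\lambda\subset\Omega\subset B_{\lambda^A}$. Put
$$W=W_X=g*q,\qquad\alpha=2-s,\qquad\delta=\min(s,2-s).$$
Then $U(X\cup\{y\})-U(X)=W(y)$.

Up to a positive constant, $g$ is the fundamental solution of $(-\Delta)^{\alpha/2}$. Also $(-\Delta)^{\alpha/2}u(y)$ is a positive multiple of $\int(2u(y)-u(y+h)-u(y-h))|h|^{-2-\alpha}dh$. This gives a maximum principle:

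**(MP)** If $\mu$ is a finite signed measure and $g*\zeta_\varepsilon*\mu$ has a positive global maximum at $y$, then $\zeta_\varepsilon*\mu(y)>0$. At a negative global minimum, $\zeta_\varepsilon*\mu(y)<0$.

The next lemma adapts an idea of Thoma [Th] for Coulomb gases.

**Lemma 6.** *For every bounded integrable $p\ge0$,*
$$\mathbb E\exp\Big(-\beta\int pW-\beta\,\mathsf U(p)\Big)\le\exp\Big(\beta M\int p\Big).$$
*Each correlation function $\rho_n$ is bounded, uniformly in $\Omega$ and $V$.*

*Proof.* For $0\le t\le1$, let $\mathbb E_t$ refer to the gas with potential $V+t\,g*p$, and let $\rho$ be its intensity, which is a bounded function. Put
$$\mu=\rho-1_\Omega+tp,\qquad u=g*\mu=\mathbb E_tW+t\,g*p.$$
The function $u$ is continuous and vanishes at infinity. On $\Omega$, Jensen's inequality gives
$$\rho=e^{-\beta(V+t\,g*p)}\,\mathbb E_te^{-\beta W}\ge e^{-\beta(M+u)}.$$
Hence $\mu\ge0$ on $\{u<-M\}$.

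Suppose that $\min u<-M$. For small $\varepsilon$, a minimum point $y$ of $\zeta_\varepsilon*u$ then satisfies $B(y,\varepsilon)\subset\{u<-M\}$, which contradicts (MP). So $u\ge-M$, and
$$\frac d{dt}\log\mathbb Ee^{-\beta t\int pW}=-\beta\int p\,\mathbb E_tW\le\beta M\int p+2\beta t\,\mathsf U(p).$$
Integrating in $t$ proves the first claim.

The function $\tilde g=(1+|x|^2)^{-s/2}$ equals $g*p_0$, where $p_0$ is a positive multiple of $(1+|x|^2)^{-(4-s)/2}$. This is the equation satisfied by the Hardy–Littlewood–Sobolev optimizer [Li]. Since $g-\tilde g$ is nonnegative and integrable, $W\ge p_0*W-C$. The first claim, with $p=np_0(\cdot-y)$, thus bounds $\mathbb Ee^{-n\beta W(y)}$ uniformly in $y$. Finally,
$$\rho_n(y_1,\dots,y_n)\le e^{n\beta M}\,\mathbb E\prod_ie^{-\beta W(y_i)},$$
and Hölder's inequality applies. ∎

**Lemma 7.** *Let $n_*=\sup_y|q|(B(y,1))$ and $\Theta=n_*+\sup_{r\ge1,\,z}r^{-s}D_r(z)$. Then $\mathbb E\,\Theta^2\le C(\varepsilon)\lambda^\varepsilon$ for every $\varepsilon>0$.*

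*Proof.* Put $\bar g=\zeta*g$ and $\bar W=\bar g*q$. Both $|\bar g-g|$ and $|\nabla^2\bar g|$ are $O(|x|^{-2-s})$ at infinity. Hence
$$\|\nabla^2\bar W\|_\infty\le Cn_*,\qquad\sup_y\int_{B(y,1)}|W-\bar W|\le Cn_*,$$
$$\bar W(x)\le W_{X\setminus\{x\}}(x)+Cn_*\qquad(x\in X).$$
By (MP), a positive global maximum of $\bar W$ lies within distance $1$ of a particle. A negative global minimum lies within distance $1$ of $\Omega$. The gradient vanishes at such points, so
$$\|\bar W\|_\infty\le Cn_*+\max_{x\in X}\big(W_{X\setminus\{x\}}(x)\big)_++\max_{y\in\mathbb Z^2,\ \operatorname{dist}(y,\Omega)\le2}\bar W(y)_-.$$

The definition of (G) gives
$$\mathbb E\sum_xe^{\beta W_{X\setminus\{x\}}(x)}=\int_\Omega e^{-\beta V}\le C\lambda^{2A}.$$
Lemma 6 bounds $\mathbb Ee^{-\beta\bar W(y)}$ and every moment of $X(B(y,2))$, uniformly in $y$. Bounding maxima by sums, we obtain $\mathbb E(n_*+\|\bar W\|_\infty)^n\le C(n)\lambda^{2A}$ for every $n$.

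If $f$ is admissible for $D_r(z)$, then $q(f)$ is a constant multiple of $\int W\,(-\Delta)^{\alpha/2}f$, and
$$|(-\Delta)^{\alpha/2}f(y)|\le Cr^{-\alpha}(1+|y-z|/r)^{-2-\alpha}.$$
Thus $D_r(z)\le Cr^s(n_*+\|\bar W\|_\infty)$. Taking $n$ large finishes the proof. ∎

**Proposition 8.** *For $\sqrt\lambda\le R\le\lambda$,*
$$\mathbb E\,\mathcal E(R)\le CR^2,\qquad\mathbb P\big(\mathcal E(R)>C_1(1+\beta^{-1})R^2\big)\le C\lambda^{-\delta/4}.$$

*Proof.* Choose smooth $\chi,\theta\ge0$ with $\chi^2+\theta^2=1$, $\chi=1$ on $B_{4R}$ and $\chi=0$ outside $B_{5R}$. Take $\|\chi\|_R$ and $\|\theta\|_R$ bounded by an absolute constant.

*Step 1: thinning the particles and the background.* Keep each particle $x$ independently with probability $\theta(x)$. Let $X'$ be the set of kept particles and $X''$ the rest. Their joint law is
$$Z^{-1}e^{-\beta H(X'\cup X'')}\prod_{X'}\theta\prod_{X''}(1-\theta)\,dX'dX''.$$
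Put $p=(1-\theta)1_\Omega$ and
$$\Delta=H(X)-\mathsf U(X'-\theta1_\Omega)-X'(V)=H(X)-H(X')-\int pW_{X'}-\mathsf U(p).$$
Integrate out $X''$, use $\theta\le1$, and apply Lemma 6. This gives $\mathbb Ee^{\beta\Delta}\le\exp((1+\beta M)\int p)$. By Jensen's inequality,
$$\mathbb Ee^{\beta\bar\Delta}\le e^{80(1+\beta M)R^2},\qquad \bar\Delta:=\mathbb E[\Delta\mid X]=\mathsf U(q)-\mathsf U(\theta q)+X((1-\theta)V).\tag{13}$$

*Step 2: $\bar\Delta$ controls the local energy.* Expand as in (2), and use $1-\theta(x)\theta(y)\ge\chi(x)\chi(y)$. Then
$$\bar\Delta\ge\frac12\sum_{x\ne y}\chi(x)\chi(y)g_0(x-y)+E(q)-E(\theta q)-C_2X(B_{7R}).$$
Testing $q$ against a smooth cutoff gives $X(B_{7R})\le81\pi R^2+C\Theta R^s$.

To compare $E(q)-E(\theta q)$ with $E(\chi q)$, let $f=\eta_{z,r}$ and consider
$$\epsilon(z,r)=q(f)^2-q(\theta f)^2-q(\chi f)^2.$$
It vanishes for $|z|>5R+r$.

For $r\le R$ we have $q(\chi f)=\chi(z)q(f)+O(rD_r(z)/R)$, and likewise for $\theta$. So $|\epsilon|\le C\Theta^2r^{1+2s}/R$.

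For $r>R$, both $q(\chi f)$ and $q((1-\theta)f)$ are $O(D_{2R}(0))$. Also $|q(f)|\le C\Theta\min(r^s,\lambda^{2A})$, since $|q|(\mathbb R^2)\le Cn_*\lambda^{2A}$. So $|\epsilon|\le C\Theta^2R^s\min(r^s,\lambda^{2A})$.

Integrating these bounds in (1) gives
$$|E(q)-E(\theta q)-E(\chi q)|\le C\Theta^2R^{\max(1,s)}\log\lambda\le C\Theta^2R^{2-\delta}\log\lambda.$$

For $z\in B_R$ and $r\le R$ we have $D_r(z)=D_r[\chi q](z)$. Apply Lemma 3 to $\chi q$, and bound its last term by (3). Together with the estimates above, this yields
$$\mathcal E(R)\le C_3\bar\Delta+C_4R^2+C\Theta^2R^{2-\delta}\log\lambda.$$
Both claims now follow from (13) and Lemma 7, by the inequalities of Jensen and Markov. ∎

## 7. Proof of Theorem 2

We may assume that $\lambda$ and $L$ are large. Directly from the definitions,
$$\text{if }D_r\le\Theta'r^{\max(1,s)}\text{ for all }r\ge R_1,\ \text{ then }\ \mathcal T\le CJ\,\Theta'^2\lambda^{-\delta/2}.\tag{14}$$
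Under the same hypothesis, the ranges $r\ge R_1$ contribute at most $C\Theta'^2\lambda^{-\delta/2}R_j^2$ to $\mathcal E(5R_j)$.

### Part (a)

The identity (10) also holds for (G). Use it at $z=0$, where $V$ contributes nothing. Proposition 4, Proposition 8, Lemma 7 and (14) give
$$I_+(0,a)\le\frac C{J^2}\Big(\sum_jR_j^{-2}\,\mathbb E\,\mathcal E(5R_j)+\mathbb E\,\mathcal T\Big)\le\frac CJ.$$
Pinsker's inequality gives the bound on $\tau_a$. Tightness in the vague topology follows from the bound on $\rho_1$. Any limit point has the same Laplace functional as its translate by $a$, for each $|a|\le1$. It is therefore translation invariant.

### Part (b)

Put $\nu_0=\min\{1,\kappa^2/(1+\beta)\}$. We first show that, under the hypotheses of (a),
$$m(0)\le C\lambda^{-c_1\nu_0}.\tag{15}$$
The idea is that the $J$ annuli give nearly independent random shifts to the centre.

Let $(w,k)$ be as in the definition of $m(0)$. By splitting $w$ into two parts, we may fix a coordinate vector $e$ such that $|k\cdot e|\ge|k|/\sqrt2$ whenever $w\ne0$. Put
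$$t=\min\{(1+\beta)^{-1/2},|k|^{-1}\},\qquad\vartheta=t\,k\cdot e.$$
Then $\nu_0/2\le\vartheta^2\le1$ whenever $w\neq0$.

Let $\sigma$ be uniform on $\{-1,0,1\}^J$ and independent of $X$. Set $\Phi=\Phi_{t\sigma}$ and $Y=\Phi^{-1}X$. The configuration outside $B_\lambda$ is unchanged, so $w$, $k$ and $t$ are functions of $Y$. The map $\Phi$ preserves $dX$, and $V$ is constant on $B_\lambda$. Hence
$$\mathbb P(\sigma\mid Y)\ \propto\ e^{-\beta U(\Phi_{t\sigma}Y)}.\tag{16}$$

*Step 1: $Y$ satisfies the local energy bounds.* A superscript $Y$ marks quantities computed from $Y$. We have $q^Y(f)=q(f\circ\Phi^{-1})$. For $r\le R_1$, this and (5) give $D^Y_r(z)\le C_5D_{2r}(\Phi z)$.

For $r\ge R_1$ and admissible $f$, the function $f\circ\Phi^{-1}-f$ is $O(J/r)$ and is supported in $B(z,4r)$. Hence $D^Y_r\le CJ\Theta r^{\max(1,s)}$.

The short-range terms are compared using (3) and the bi-Lipschitz bound on $\Phi$. With (14), we obtain
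$$\mathcal E^Y(5R_j)\le C_6\,\mathcal E(6R_j)+CJ^2\Theta^2\lambda^{-\delta/2}R_j^2,\qquad\mathcal T^Y\le CJ^3\Theta^2\lambda^{-\delta/2}.$$
Call $Y$ *good* if $\mathcal T^Y\le\lambda^{-\delta/8}$ and $\mathcal E^Y(5R_j)\le C_7(1+\beta^{-1})R_j^2$ for all $j$, where $C_7=C_1C_6+1$. By Lemma 7 and Proposition 8, $Y$ is good with probability at least $1-C\lambda^{-\delta/8}$.

*Step 2: the shifts are nearly independent and nondegenerate.* Let $Y$ be good, with $w\ne0$. Apply Proposition 4 to $Y$. The law (16) is then within $C\lambda^{-\delta/8}$ in total variation of the product of the laws $P_j(\sigma_j)\propto e^{-\beta h_j(t\sigma_j)}$.

Since $t^2(1+\beta)\le1$, we have $\beta(h_j(t)+h_j(-t))\le C_8$. So $\max_\pm P_j(\pm1)\ge c_2P_j(0)$, with $c_2=e^{-C_8/2}$. Pair the mass $c_2P_j(0)$ at $0$ with an equal mass at the heavier neighbour. This gives
$$\Big|\sum_{\sigma_j}P_j(\sigma_j)e^{i\vartheta\sigma_j}\Big|\le1-c_2P_j(0)\big(2-|1+e^{i\vartheta}|\big)\le1-c_3\nu_0P_j(0),$$
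where $0<c_3<1$. Let $N_0=\#\{j:\sigma_j=0\}$. The product of the right sides over $j$ is the expectation of $(1-c_3\nu_0)^{N_0}$ under $\bigotimes_jP_j$. Therefore
$$\Big|\mathbb E\big[e^{i\vartheta\sum_j\sigma_j}\mid Y\big]\Big|\le\mathbb E\big[(1-c_3\nu_0)^{N_0}\mid Y\big]+C\lambda^{-\delta/8}.$$
Unconditionally, $\sigma$ is uniform. Averaging over $Y$ thus gives
$$\mathbb E\Big|w\,\mathbb E\big[e^{i\vartheta\sum_j\sigma_j}\mid Y\big]\Big|\le(1-c_3\nu_0/3)^J+C\lambda^{-\delta/8}.\tag{17}$$

*Step 3: conclusion.* On $B_{2b}$, the map $\Phi$ is the translation by $te\sum_j\sigma_j$, which has length at most $J$. Hence
$$O_{0,k}(X)=e^{i\vartheta\sum_j\sigma_j}O_{0,k}(Y)+O(Jn(0)/b),\qquad|O_{0,k}(Y)|\le Cn(0).$$
Lemma 6 gives $\mathbb E\,n(0)^2\le C$. Condition on $Y$ and apply Cauchy–Schwarz, noting that the variable inside (17) has modulus at most $1$. We get
$$|\mathbb E[wO_{0,k}(X)]|\le C\big((1-c_3\nu_0/3)^J+\lambda^{-\delta/8}\big)^{1/2}+CJ/b.$$
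This proves (15).

Finally, let $\Omega=L\Omega_0$ and $\lambda=\sqrt L$. The bound (15), with $A=3$, applies around every $z\in\Omega$ at distance more than $2\sqrt L$ from $\partial\Omega$. The remaining points where $m(z)\ne0$ form a set of area $O(L^{3/2})$. The hypothesis of Lemma 5 holds by Lemma 6. Applying Lemma 5 with $\ell=L$ gives
$$\mathbb E\,\mathcal B(\Omega)\le CL^{2-c_1\nu_0/2}+CL^{7/4}.$$
This is (b), with $c_0=\min(c_1/2,1/4)$. ∎
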